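\documentclass[11pt,reqno]{article}
\usepackage[sc]{mathpazo}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\tPhi}{\widetilde\Phi}
\newcommand{\tg}{\widetilde g}
\newcommand{\eps}{\varepsilon}
\newcommand{\hook}{\lrcorner\,}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\im}{Im}
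\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{center}
  \LARGE\bfseries Complete Spin(7)-manifolds with\\
  free three-torus symmetry
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
  Madsen showed that \(\Spin(7)\)-metrics with a free three-torus symmetry
  arise from torus bundles over tri-symplectic four-manifolds, by solving a
  flow for a short time. We prove that every three-torus bundle over a
  multi-Taub-NUT four-manifold carries data for which the flow exists for all
  time and the metric is complete. The holonomy equals \(\Spin(7)\) exactly
  when the Chern class has rank three. The metrics are toric and have quartic
  volume growth. The construction also gives complete manifolds of infinite
  topological type with holonomy \(\Spin(7)\) and \(G_2\).
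\end{abstract}

{\let\thefootnote\relax\footnotetext{2020 Mathematics Subject
  Classification: Primary 53C29; Secondary 53C25, 53D20}}

\section{Introduction}

The first complete metrics of exceptional holonomy were found by Bryant and
Salamon \cite{BS}, soon after Bryant's proof of local existence
\cite{Bryant}, and compact examples are due to Joyce
\cite{Joyce96,Joyce}. Later complete examples include Kovalev's
asymptotically cylindrical \(\Spin(7)\)-manifolds \cite{Kovalev} and the
metrics on circle bundles of Foscolo, Haskins and Nordstr\"om \cite{FHN} and
Foscolo \cite{Foscolo}. Cavalleri \cite{Cavalleri} passed from circle bundles
to two-torus bundles. His \(\Spin(7)\)-metrics have volume growth \(r^6\), and
two of them are the first complete examples of full holonomy that are toric in
the sense of Madsen and Swann \cite{MS-Spin7}. For three-torus bundles the
available theory is local. Madsen \cite{Madsen} proved that a
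\(\Spin(7)\)-manifold with a free multi-Hamiltonian \(T^3\) action reduces to
a tri-symplectic four-manifold, and that a flow inverts the reduction near the
initial hypersurface. His explicit solutions of the flow are complete only
when they are locally products. For \(G_2\)-manifolds with \(T^3\) symmetry
and orbits of constant volume, Yao and Zhou \cite{YZ} have shown that
completeness forces the holonomy to reduce.

In this paper we prove a global existence theorem for Madsen's inversion,
Theorem~\ref{thm:main}. On every \(T^3\)-bundle over a multi-Taub-NUT
four-manifold we find data whose flow exists for all time and gives a complete
metric, and we determine the holonomy. To our knowledge these are the first
complete metrics of holonomy \(\Spin(7)\) with a free \(T^3\) symmetry, the
first with quartic volume growth, and the first toric ones that realise
infinitely many topological types. We also obtain analogues, with holonomy
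\(\Spin(7)\) and \(G_2\), of the manifolds of infinite topological type of
Anderson, Kronheimer and LeBrun \cite{AKL}.

Several ingredients come from earlier work. We use the toric ansatz of
\cite{MS-Spin7}, and we add up Gibbons-Hawking potentials \cite{GH} in the way
that Li \cite{Li} and Ma \cite{Ma} do for Calabi-Yau metrics of Taub-NUT type.
Linear superposition of exceptional forms is suggested in Gubser's lectures
\cite{Gubser}, and our final perturbation is a non-compact version of Joyce's
\cite{Joyce96,Joyce}. What is new is an explicit closed four-form attached to
a family of disjoint lines in \(\bR^4\), and a correction that makes its error
small in \(L^2\).

Section~\ref{sec:super} constructs this closed form and an approximate
\(\Spin(7)\)-structure, and section~\ref{sec:pert} removes the torsion. In
section~\ref{sec:inv} we compute the holonomy, show that the flow exists for
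all time and deduce the main theorem. We close with two families of simply
connected examples.

\section{Superposition via a closed four-form}
\label{sec:super}

A \(\Spin(7)\)-structure on an eight-manifold is a four-form that in a
suitable coframe \(\alpha_0,\dots,\alpha_3,\vartheta_0,\dots,\vartheta_3\)
reads
\begin{equation}
  \label{eq:model}
  \Phi=\tfrac12\omega^2+\im\Omega,\qquad
  \omega=\sum_{j=0}^3\alpha_j\wedge\vartheta_j,\qquad
  \Omega=\bigwedge_{j=0}^3(\alpha_j+i\vartheta_j).
\end{equation}
The coframe is orthonormal for the associated metric \(g\), and \(\Phi\) is
self-dual. The structure is torsion-free when \(d\Phi=0\). In that case
\(\Phi\) is parallel and \(g\) is Ricci-flat \cite{Bryant,Joyce}.

Put \(T^4=\bR^4/2\pi\bZ^4\). Consider a principal \(T^4\)-bundle with
connection \(\theta=(\theta_0,\dots,\theta_3)^t\) over an open subset of
\(\bR^4\) with coordinates \(x_0,\dots,x_3\). For \(v\in\bR^4\) let \(U_v\) be
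the generating vector field and let \(v^\flat=v^tdx\). We write \(U_j\) for
\(U_{e_j}\), where \(e_0,\dots,e_3\) is the standard basis. Given a positive
definite symmetric matrix \(V\) of functions on the base, we follow
\cite{MS-Spin7} and take \(\alpha=(\det V)^{1/2}V^{-1/2}dx\) and
\(\vartheta=V^{-1/2}\theta\). Then \eqref{eq:model} becomes
\begin{equation}
  \label{eq:ansatz}
  \Phi(V,\theta)=\tfrac12\det V\,(dx^tV^{-1}\theta)^2
  +\det V\sum_j\theta_j\wedge{\star}dx_j-\sum_jdx_j\wedge{\star}\theta_j,
\end{equation}
with metric \(\theta^tV^{-1}\theta+dx^t\adj(V)\,dx\). Here \(\star\) is the
Hodge star of \(\bR^4\), and \({\star}\theta_j=U_j\hook\theta_{0123}\). The
formula is invariant under simultaneous \(\SO(4)\) rotations of \(x\),
\(\theta\) and \(V\). By Jacobi's identity for the minors of \(V^{-1}\), its
non-constant coefficients are minors of \(V\), up to sign.

When \(V=\diag(H,1,1,1)\) we have
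\begin{equation}
  \label{eq:GH}
  \begin{gathered}
    \Phi(V,\theta)=\theta_{123}\wedge dx_0+\sum_{i=1}^3\kappa_i\wedge\tau_i
    +H\theta_0\wedge dx_{123},\\
    \kappa_i=dx_0\wedge\theta_i-\theta_{jk},\qquad
    \tau_i=\theta_0\wedge dx_i+H\,dx_{jk},
  \end{gathered}
\end{equation}
where \((ijk)\) is a cyclic permutation of \((123)\). Suppose \(H\) is
independent of \(x_0\), \(d\theta_0=-{\star}(dx_0\wedge dH)\), and
\(\theta_1,\theta_2,\theta_3\) are closed. Then \eqref{eq:GH} is locally the
product of flat \(\bR^4\) with the Gibbons-Hawking hyperK\"ahler structure
\((\tau_1,\tau_2,\tau_3)\). The poles of \(H\) form parallel lines in
\(\bR^4\). We shall superpose such solutions for several directions.

Fix pairwise linearly independent primitive vectors \(v_1,\dots,v_m\in\bZ^4\).
Put \(u_a=v_a/|v_a|\) and \(\Pi_a=1-u_au_a^t\). Unless stated otherwise,
constants \(C\) depend only on these vectors and on the number of derivatives
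involved.

\begin{definition}
  A \emph{configuration} is a finite or countable family
  \(\cL=\cL_1\cup\dots\cup\cL_m\) of disjoint affine lines in \(\bR^4\), where
  \(\cL_a\) is non-empty and consists of lines parallel to \(v_a\). We write
  \(\delta_\ell\) for the distance from \(\ell\in\cL\) to the union of the
  other lines, and set
  \[
    \eps=\eps(\cL)=\sum_{\ell\in\cL}\delta_\ell^{-1/16}.
  \]
\end{definition}

For a finite configuration, \(\eps\) can be made arbitrarily small by a
dilation. We assume from now on that \(\eps\le\frac12\). Let \(\rho_\ell\) be
the distance to \(\ell\), put \(\rho=\min_\ell\rho_\ell\), and define
\[
  w_s=\sum_\ell(1+\rho_\ell)^{-s},\qquad
  q=\sum_{\ell\nparallel\ell'}(1+\rho_\ell)^{-1}(1+\rho_{\ell'})^{-1},\qquad
  \mu=\sum_\ell\rho_\ell^{-1/2}.
\]
At each point the inequality \(\rho_\ell\ge\delta_\ell/2\) fails for at most
one line. Hence \(w_s\le C\) for \(s\ge\frac12\), and the Cauchy-Schwarz
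inequality gives
\begin{equation}
  \label{eq:weights}
  q\le w_1^2\le C\min(1,\mu),\qquad
  w_2^2\le C\sum_\ell\rho_\ell^{-5/2},\qquad
  w_1\le C(1+\rho)^{-1/2}.
\end{equation}

On the complement \(\cU\) of the lines put
\[
  f_a=\sum_{\ell\in\cL_a}\frac{|v_a|}{2\rho_\ell},\qquad
  B_a=-{\star}(u_a^\flat\wedge df_a),\qquad
  V=1+\sum_af_au_au_a^t.
\]
Each \(f_a\) is harmonic and constant along \(u_a\), so \(B_a\) is closed. The
set \(\cU\) is simply connected, and \(H_2(\cU,\bZ)\) is freely generated by
small spheres linking the lines. The period of \(\sum_bu_bB_b\) over the
sphere linking \(\ell\in\cL_a\) is \(2\pi v_a\). Thus there is a principal
\(T^4\)-bundle \(Y_0\to\cU\) with a connection \(\theta\) such that
\(d\theta=\sum_au_aB_a\).

A minor of \(V\) has degree at most one in each \(f_a\). So
\eqref{eq:ansatz} gives
\begin{equation}
  \label{eq:expand}
  \Phi(V,\theta)=\Phi^0+\sum_af_a\Phi^a
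  +(\text{terms divisible by some \(f_af_b\), \(a\ne b\)}),
\end{equation}
where \(\Phi^0=\Phi(1,\theta)\) and
\(\Phi^a=\frac12(dx^t\Pi_a\theta)^2+\sum_j\theta_j\wedge{\star}dx_j\). Let
\(S^{ab}=S^{ba}\) be \(|u_a\wedge u_b|^2\) times the orthogonal projection
onto \(\{u_a,u_b\}^\perp\), and put
\(\Xi^{ab}=\sum_{i,j}S^{ab}_{ij}\,\theta_i\wedge{\star}dx_j\).

\begin{proposition}
  \label{prop:closed}
  The following four-form on \(Y_0\) is closed:
  \[
    \Psi=\Phi^0+\sum_af_a\Phi^a+\sum_{a<b}f_af_b\,\Xi^{ab}.
  \]
\end{proposition}

\begin{proof}
  Let \(\iota_a\) be contraction with \(U_{u_a}\). On invariant forms we have
  \begin{equation}
    \label{eq:d}
    d=d_0+\sum_aB_a\wedge\iota_a,
  \end{equation}
  where \(d_0\) differentiates only the coefficients in the coframe
  \((dx,\theta)\). Rotate so that \(u_a=e_0\). By \eqref{eq:GH},
  \[
    \iota_a\Phi^0=dx_{123}+\sum_i\kappa_i\wedge dx_i,\qquad
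    \Phi^a=\theta_0\wedge dx_{123}+\sum_i\kappa_i\wedge dx_{jk},
  \]
  while \(B_a=-\sum_i(\partial_if_a)\,dx_{jk}\). Hence
  \(df_a\wedge\Phi^a+B_a\wedge\iota_a\Phi^0=0\), and therefore
  \[
    d\Bigl(\Phi^0+\sum_af_a\Phi^a\Bigr)
    =\sum_{a,b}f_aB_b\wedge\iota_b\Phi^a.
  \]
  Put \(z=\Pi_au_b\). Then
  \(\iota_b\Phi^a=-\sum_jz^\flat\wedge(\Pi_ae_j)^\flat\wedge\theta_j
  +{\star}u_b^\flat\), and \(B_b\wedge{\star}u_b^\flat=0\) for reasons of
  degree. Since \(\langle u_b,z\rangle=|z|^2\) and
  \(|z|^2\Pi_a-zz^t=S^{ab}\), we find
  \[
    B_b\wedge\iota_b\Phi^a
    =\sum_j\langle u_b\wedge\nabla f_b,\,z\wedge\Pi_ae_j\rangle\,
    dx_{0123}\wedge\theta_j
    =dx_{0123}\wedge\theta^tS^{ab}\nabla f_b.
  \]
  As \(S^{aa}=0\) and \(S^{ab}=S^{ba}\), the double sum above equals
  \(\sum_{a<b}dx_{0123}\wedge\theta^tS^{ab}\nabla(f_af_b)\). On the other hand
  \(d\theta_i\wedge{\star}dx_j=0\), so
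  \(d(f\,\Xi^{ab})=-dx_{0123}\wedge\theta^tS^{ab}\nabla f\) for every function
  \(f\) on \(\cU\). The two contributions cancel.
\end{proof}

We next complete \(Y_0\) over the lines. Fix \(\ell\in\cL_a\). The two-form
\(\sum_{b\ne a}u_bB_b\) is smooth and closed on the tube \(\{\rho_\ell<3\}\).
Let \(A_\ell\) be the primitive obtained from the radial contraction of the
tube onto \(\ell\). Each function \(1+\rho_{\ell'}\) varies by a bounded
factor on a cross-section of the tube. Consequently \(A_\ell\), the \(f_b\)
with \(b\ne a\), and their derivatives are bounded by \(Cq\) on the tube.

The connection \(\theta^\ell=\theta-A_\ell\) has curvature \(u_aB_a\). Let
\(T_a\subset T^4\) be the circle generated by \(v_a\). Let \(Z_\ell\) be the
Gibbons-Hawking space over a cross-section of the tube, with circle \(T_a\)
and potential \(H=1+f_a\). The circle has period \(2\pi|v_a|\) and the pole of
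\(H\) is \(|v_a|/2\rho_\ell\). So the hyperK\"ahler structure extends smoothly
over one added fixed point, near which the projection is the Hopf map
\cite{GH,AKL}; we include this point in \(Z_\ell\). Over the simply connected
set \(\{0<\rho_\ell<3\}\), torus bundles with connection are determined by
their curvature. We may therefore identify \((Y_0,\theta^\ell)\) there with
the free part of
\begin{equation}
  \label{eq:tube}
  \bR\times(Z_\ell\times_{T_a}T^4).
\end{equation}
Gluing in these models gives a \(T^4\)-manifold \(Y=Y(\cL)\) and a smooth
proper map \(x\colon Y\to\bR^4\). The set \(Y\setminus Y_0\) is a closed
submanifold of codimension four, and points over \(\ell\in\cL_a\) have
stabiliser \(T_a\).

Fix a smooth function \(\zeta=\zeta(\rho)\) with values in \([0,1]\), equal to
\(0\) for \(\rho\le1\) and to \(1\) for \(\rho\ge2\). On the tube about
\(\ell\in\cL_a\) put
\[
  \widetilde V=1+f_au_au_a^t+\zeta\sum_{b\ne a}f_bu_bu_b^t,\qquad
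  \widetilde\theta=\theta^\ell+\zeta A_\ell,
\]
and outside the tubes put \(\widetilde V=V\), \(\widetilde\theta=\theta\). Let
\(\tPhi=\Phi(\widetilde V,\widetilde\theta)\), with metric \(\tg\). For an
invariant tensor \(\gamma\) on \(\{\rho\ge1\}\) and a function \(b\), we write
\(\gamma=O(b)\) if the coefficients of \(\gamma\) in the coframe
\((dx,\theta)\), \emph{and their derivatives of each order}, are bounded by
\(Cb\). We say that a \(\Spin(7)\)-structure has \emph{bounded geometry} if
its metric is complete, the injectivity radius has a positive lower bound, and
the curvature, the four-form and their covariant derivatives are bounded.

\begin{proposition}
  \label{prop:approx}
  The form \(\tPhi\) is a smooth invariant \(\Spin(7)\)-structure on \(Y\),
  closed on \(\{\rho\le1\}\). It has bounded geometry, with bounds depending
  only on \(v_1,\dots,v_m\), and balls of radius \(r\ge1\) have volume between
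  \(C^{-1}r^4\) and \(Cr^4\). The difference \(D=\tPhi-\Psi\) satisfies
  \[
    |D|_{\tg}\le Cq\quad\text{on }Y_0,\qquad
    D=O(q)\quad\text{on }\{\rho\ge1\},
  \]
  and \(d\tPhi=dD\) as distributions on \(Y\).
\end{proposition}

\begin{proof}
  On \(\{\rho_\ell\le1\}\) the form \(\tPhi\) is the smooth torsion-free
  structure \eqref{eq:GH} on \eqref{eq:tube}. The regular part
  \(H-|v_a|/2\rho_\ell\) of the potential is harmonic and lies between \(1\)
  and \(C\) on \(\{\rho_\ell<6\}\). So these models belong to a family that is
  precompact in the smooth topology. On \(\{\rho\ge\frac12\}\) the quantities
  \(\widetilde V\), \(\widetilde V^{-1}\), \(d\widetilde\theta\) and their
  derivatives are bounded, and radial gauges over balls of radius \(\frac14\)
  provide uniform charts. Since \(\adj\widetilde V\ge1\), the proper map \(x\)
  is \(1\)-Lipschitz, and so \(\tg\) is complete. This proves bounded
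  geometry.

  The volume measure pushes forward to \((2\pi)^4\det\widetilde V\,dx\), and
  \(1\le\det\widetilde V\le C(1+\rho^{-1})\). Thus the preimage of a unit ball
  of \(\bR^4\) has volume between \(C^{-1}\) and \(C\). By the local
  descriptions its diameter is at most \(C\). The volume growth follows.

  On \(\{\rho\ge1\}\) we have \(f_a=O(w_1)\) and \(f_af_b=O(q)\) for
  \(a\ne b\). Also \(\widetilde V-V\) and \(\widetilde\theta-\theta\) are
  \(O(q)\). So \(D=O(q)\) by \eqref{eq:expand}.

  On \(\{\rho_\ell\le1\}\), \(\ell\in\cL_a\), rotate so that \(u_a=e_0\) and
  write
  \[
    \Psi=\Phi(1+f_au_au_a^t,\theta)+\sum_{b\ne a}f_b(\Phi^b+f_a\Xi^{ab})
    +\sum_{b<c,\ b,c\ne a}f_bf_c\,\Xi^{bc}.
  \]
  The coframe \(H^{-1/2}\theta^\ell_0\), \(\theta^\ell_i\), \(dx_0\),
  \(H^{1/2}dx_i\), \(i=1,2,3\), is orthonormal. It changes by at most \(Cq\)
  when \(\theta^\ell\) is replaced by \(\theta\), so the first term is within
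  \(Cq\) of \(\tPhi\). Each monomial of \(\Phi^b\) or \(\Xi^{bc}\) contains at
  most one factor \(\theta_0\) and at least one of \(dx_1,dx_2,dx_3\), so
  these forms are bounded. Since \(S^{ab}u_a=0\), each monomial of
  \(\Xi^{ab}\) contains no \(\theta_0\) and at least two of
  \(dx_1,dx_2,dx_3\). So \(f_a\Xi^{ab}\) is bounded too. As \(f_b\le Cq\) for
  \(b\ne a\), we get \(|D|_{\tg}\le Cq\).

  In particular \(\Psi\) is bounded, and it is closed off a submanifold of
  codimension four. Cutting off a test form at distance \(s\) from this
  submanifold causes an error of order \(s^3\). So \(d\Psi=0\) as a
  distribution on \(Y\).
\end{proof}

\section{Perturbation via Hodge theory}
\label{sec:pert}

We wish to solve for a torsion-free structure in \(L^2\). When \(m\ge2\) the
integral of \(q^2\) diverges logarithmically, so the bound on \(D\) is not
good enough. However, a little extra decay away from the lines makes the
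integral small.

\begin{proposition}
  \label{prop:E}
  The quantity \(E=\bigl(\int_{\bR^4}q^2\mu\bigr)^{1/2}\) satisfies
  \(E\le C\eps^4\).
\end{proposition}

\begin{proof}
  Let \(\ell,\ell'\in\cL\) be non-parallel and at distance \(d\), let
  \(n\in\cL\) be arbitrary, and put \(r=\rho_\ell+\rho_{\ell'}\ge d\). As the
  lines are not parallel, the set \(\{t\le r\le2t\}\) has diameter at most
  \(Ct\). On this set, for \(s\in\{\frac14,\frac12\}\),
  \[
    \rho_\ell^{-2}\rho_{\ell'}^{-2}\rho_n^{-s}
    =r^{-2}(\rho_\ell^{-1}+\rho_{\ell'}^{-1})^2\rho_n^{-s}
    \le Ct^{-2}\bigl(\rho_\ell^{-2-s}+\rho_{\ell'}^{-2-s}+\rho_n^{-2-s}\bigr).
  \]
  Lines have codimension three and \(2+s<3\), so the integral of the
  right-hand side over this set is at most \(Ct^{-s}\). Summing dyadically
  gives
  \begin{equation}
    \label{eq:dyadic}
    \int_{r\ge t}\rho_\ell^{-2}\rho_{\ell'}^{-2}\rho_n^{-s}\le Ct^{-s}.
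  \end{equation}
  Where \(\rho_n\ge\delta_n/2\) we use
  \(\rho_n^{-1/2}\le C\delta_n^{-1/4}\rho_n^{-1/4}\) and apply
  \eqref{eq:dyadic} with \(s=\frac14\), \(t=d\). Where \(\rho_n<\delta_n/2\)
  we have \(r\ge\delta_n/2\), because one of \(\ell,\ell'\) differs from
  \(n\). There we take \(s=\frac12\), \(t=\max(d,\delta_n/2)\). Together these
  give
  \[
    \int_{\bR^4}\rho_\ell^{-2}\rho_{\ell'}^{-2}\rho_n^{-1/2}
    \le Cd^{-1/4}\delta_n^{-1/4}
    \le C(\delta_\ell\delta_{\ell'})^{-1/8}\delta_n^{-1/4}.
  \]
  Summing over \(n\), we see that \(\rho_\ell^{-1}\rho_{\ell'}^{-1}\) has norm
  at most \(C\eps^2(\delta_\ell\delta_{\ell'})^{-1/16}\) in
  \(L^2(\mu\,dx)\). Now sum over \(\ell\) and \(\ell'\).
\end{proof}

Anti-self-dual four-forms are tangent to the space of \(\Spin(7)\)-structures.
We use Hodge theory of the flat model to convert the slowly decaying part of
\(D\) into such a form. Norms on \(Y\) refer to \(\tg\).

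\begin{proposition}
  \label{prop:split}
  There are invariant four-forms \(\eta\) and \(e\) on \(Y\), with \(\eta\)
  smooth and anti-self-dual, such that \(d\tPhi=d\eta+de\) as distributions
  and
  \[
    \norm\eta_{W^{7,4}}^2+\norm e_{L^2}+\norm{de}_{W^{6,2}}\le CE.
  \]
\end{proposition}

\begin{proof}
  For invariant forms supported in \(\{\rho\ge1\}\), Sobolev norms on \(Y\)
  are uniformly equivalent to those of the coefficient functions on \(\bR^4\).
  Regard \(R=\zeta D\) as a smooth function on \(\bR^4\) with values in the
  exterior algebra on the symbols \(dx_j,\theta_j\). Each of its derivatives
  is bounded by \(Cq\). By \eqref{eq:weights}, \(q\) is bounded and
  \(\int(q^3+q^4)\le CE^2\).

  Let \(*_0\) be the Hodge star of \(\Phi^0\), let \(R^+=\frac12(R+*_0R)\),
  and let \(\Gamma=1/(4\pi^2|x|^2)\). Define \(R_j\) to be the convolution of
  \(\partial_j\Gamma\) with \(R^+\). The kernel lies in \(L^{6/5}+L^{3/2}\),
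  and \(R^+\) and its derivatives lie in \(L^6\cap L^3\). So \(R_j\) is smooth
  and tends to zero at infinity. The derivative
  \(\partial_iR_j=\partial_jR_i\) is a second order Riesz transform of
  \(R^+\), and \(\sum_j\partial_jR_j=-R^+\). Put
  \[
    \beta=-2\sum_j\partial_{x_j}\hook R_j,\qquad \eta_0=R-d_0\beta.
  \]
  On four-forms we have
  \(*_0(dx_i\wedge(\partial_{x_j}\hook\gamma))
  =\partial_{x_i}\hook(dx_j\wedge*_0\gamma)\). Since \(\partial_iR_j\) is
  self-dual and symmetric in \(i,j\), it follows that
  \((1+*_0)d_0\beta=-2\sum_j\partial_jR_j=2R^+\). Thus \(*_0\eta_0=-\eta_0\).

  Riesz transforms commute with derivatives and are bounded on \(L^4\). By
  \cite{CF} they are also bounded on \(L^2\) with any Muckenhoupt \(A_2\)
  weight, with norm controlled by the \(A_2\) constant. The weights
  \(\rho_\ell^{-1/2}\) are of class \(A_2\), with a constant independent of
  \(\ell\). Summing over \(\ell\), we obtain for each \(k\ge0\)
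  \begin{equation}
    \label{eq:CZ}
    \int\bigl(|\partial^{k+1}\beta|^2+|\partial^k\eta_0|^2\bigr)\mu
    +\int|\partial^k\eta_0|^4\le CE^2.
  \end{equation}
  Hardy's inequality
  \(\int_0^\infty s^{-1/2}|b|^2ds\le16\int_0^\infty s^{3/2}|b'|^2ds\) holds
  for \(C^1\) functions \(b\) tending to zero at infinity. Applied along the
  rays normal to \(\ell\), it gives
  \(\int\rho_\ell^{-5/2}|\beta|^2\le16\int\rho_\ell^{-1/2}|\partial\beta|^2\).
  By \eqref{eq:weights} and \eqref{eq:CZ} we then have
  \begin{equation}
    \label{eq:Hardy}
    \int w_2^2\,|\beta|^2\le CE^2.
  \end{equation}

  Now let \(*\) be the Hodge star of \(\tg\), and define forms on \(Y\) by
  \begin{gather*}
    \eta=\tfrac12(1-*)(\zeta\eta_0),\qquad e'=(1-\zeta^2)D,\\
    e''=\zeta\,d_0\beta-d(\zeta\beta),\qquad
    e'''=\tfrac12(1+*)(\zeta\eta_0).
  \end{gather*}
  With \(e=e'+e''+e'''\) we have \(D=d(\zeta\beta)+\eta+e\), so
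  \(d\tPhi=d\eta+de\). The bound on \(\eta\) follows from \eqref{eq:CZ}.

  The form \(e'\) is supported in \(\{\rho\le2\}\). There \(\mu\ge2^{-1/2}\),
  the function \(q\) varies by a bounded factor on each cross-section, and
  \(\rho^{-1}\) is integrable on cross-sections. Hence
  \[
    \norm{e'}_{L^2}^2\le C\int_{\rho\le2}q^2\rho^{-1}
    \le C\int_{\rho\le2}q^2\le CE^2.
  \]
  Moreover \(de'=(1-\zeta^2)d\tPhi-d(\zeta^2)\wedge D\) is smooth, supported
  in \(\{1\le\rho\le2\}\) and \(O(q)\). So \(\norm{de'}_{W^{6,2}}\le CE\).

  By \eqref{eq:d} we have
  \(e''=-d\zeta\wedge\beta-\zeta\sum_aB_a\wedge\iota_a\beta\), where
  \(d\zeta\) and \(B_a\) are \(O(w_2)\). We also have
  \(e'''=\frac12\zeta(*-*_0)\eta_0\), where \(*-*_0=O(w_1)\). Since
  \(w_2^2\le w_1^2\le C\mu\), the estimates \eqref{eq:CZ} and
  \eqref{eq:Hardy} bound both \(e''\) and \(e'''\) by \(CE\) in \(W^{7,2}\).
\end{proof}

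The next result adapts Joyce's method \cite{Joyce96,Joyce}. It needs no
information about the geometry at infinity beyond boundedness.

\begin{proposition}
  \label{prop:pert}
  Let \(\tPhi\) be a \(\Spin(7)\)-structure of bounded geometry on a manifold
  \(Y\). There are \(s_0,C>0\), depending only on the bounds, with the
  following property. Suppose \(d\tPhi=d\eta+de\), where \(\eta\) is smooth
  and anti-self-dual and
  \[
    \norm\eta_{W^{7,4}}^2+\norm e_{L^2}+\norm{de}_{W^{6,2}}\le s\le s_0.
  \]
  Then \(Y\) has a smooth torsion-free \(\Spin(7)\)-structure \(\Phi\) with
  \(\norm{\Phi-\tPhi}_{C^2}\le Cs^{1/2}\). The difference \(\Phi-\tPhi\) lies
  in \(L^4\) and tends to zero at infinity together with its first derivative.
  Every symmetry of \((\tPhi,\eta,e)\) preserves \(\Phi\).
\end{proposition}

\begin{proof}
  The weakly closed four-forms form a closed subspace of \(L^2\). Let \(\pi\)
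  be the projection onto its orthogonal complement. Then \(d\pi\gamma=d\gamma\).
  Also \(d{*}\pi\gamma=0\), since \(\pi\gamma\) is orthogonal to the
  differentials of compactly supported three-forms. So
  \(\cT\gamma=(1-*)\pi\gamma\) is anti-self-dual and satisfies
  \[
    d\cT\gamma=d\gamma=-d{*}\cT\gamma,\qquad
    \norm{\cT\gamma}_{L^2}\le2\norm\gamma_{L^2}.
  \]
  Cover \(Y\) by balls of a fixed small radius whose doubles have bounded
  overlap. Summing the interior estimates for \(d+d^*\) gives
  \begin{equation}
    \label{eq:T}
    \norm{\cT\gamma}_{W^{7,2}}
    \le C\bigl(\norm\gamma_{L^2}+\norm{d\gamma}_{W^{6,2}}\bigr).
  \end{equation}

  The infinitesimal action on \(\tPhi\) identifies trace-free symmetric
  endomorphisms with anti-self-dual four-forms \cite{Bryant,Joyce}. If the
  endomorphism \(a\) corresponds to \(\gamma\), write
  \(\exp(a)^*\tPhi=\tPhi+\gamma+K(\gamma)\). This form is a
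  \(\Spin(7)\)-structure. In adapted frames \(K\) is a fixed smooth map with
  \(K(0)=0\) and \(dK(0)=0\). Let \(\norm\cdot_j\) be the \(W^{7,2}\)-norm on
  the \(j\)th ball. In dimension eight this space is an algebra and embeds in
  \(C^{2,1/2}\). So, for \(\norm\gamma_j,\norm{\gamma'}_j\le1\),
  \[
    \norm{K(\gamma)-K(\gamma')}_j
    \le C\bigl(\norm\gamma_j+\norm{\gamma'}_j\bigr)\norm{\gamma-\gamma'}_j.
  \]
  We have \(\sum_j\norm\eta_j^4\le Cs^2\). Hence
  \(\norm{K(-\eta)}_{W^{7,2}}\le Cs\) and \(\sup_j\norm\eta_j\le Cs^{1/2}\).

  Consider the map
  \[
    \xi\longmapsto-\cT\bigl(e+K(\xi-\eta)\bigr)
  \]
  on anti-self-dual forms of class \(W^{7,2}\). By \eqref{eq:T} the image of
  \(0\) has norm at most \(C_1s\). On the ball of radius \(2C_1s\) the map has
  Lipschitz constant at most \(Cs^{1/2}\), which is less than \(\frac12\) when
  \(s_0\) is small. So it has a unique fixed point \(\xi\) in this ball. Put
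  \(\gamma=\xi-\eta\) and \(\Phi=\tPhi+\gamma+K(\gamma)\). Then
  \[
    d\Phi=d\bigl(e+\xi+K(\gamma)\bigr)=0.
  \]

  The form \(\gamma\) is of class \(C^{2,1/2}\), and it solves the
  anti-self-dual part of \(d^*d(\gamma+K(\gamma))=-d^*d\tPhi\). The
  anti-self-dual part of \(d^*d\gamma\) is \(\frac12\Delta\gamma\), so this
  quasi-linear system is elliptic for small \(\gamma\). Schauder theory shows
  that \(\gamma\) is smooth. The claims about size and decay follow from
  \(\sum_j\norm\gamma_j^4\le Cs^2\), and invariance follows from uniqueness of
  \(\xi\).
\end{proof}

By Propositions \ref{prop:approx}--\ref{prop:pert} there is an \(\eps_0>0\),
depending only on \(v_1,\dots,v_m\), such that for \(\eps(\cL)\le\eps_0\) the
manifold \(Y(\cL)\) has a \(T^4\)-invariant torsion-free
\(\Spin(7)\)-structure \(\Phi\) with
\begin{equation}
  \label{eq:close}
  \norm{\Phi-\tPhi}_{C^2}\le C\eps^2.
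\end{equation}
Its metric \(g\) is uniformly equivalent to \(\tg\). So \(g\) is complete and
has quartic volume growth, and by \eqref{eq:close} it has bounded curvature.

\section{Inversion for all time}
\label{sec:inv}

We now study the manifolds \((Y,\Phi)\) just constructed. We shall often use
the following consequence of Cartan's formula: if commuting vector fields
preserve a closed form, then contracting the form with them gives a closed
form. In particular, a full contraction is constant. Recall that a
torsion-free \(\Spin(7)\)-manifold with an effective \(T^4\) symmetry is
\emph{toric} if the one-forms \(\Phi(U_i,U_j,U_k,\cdot)\) have invariant
primitives, called multi-moment maps \cite{MS-Spin7}.

\begin{proposition}
  \label{prop:top}
  The manifold \((Y,\Phi)\) is toric. The groups \(\pi_2(Y)\) and \(\pi_1(Y)\)
  are the kernel and cokernel of the map
  \(\bigoplus_{\ell\in\cL}\bZ\to\bZ^4\) that sends \(\ell\in\cL_a\) to
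  \(v_a\).
\end{proposition}

\begin{proof}
  Removing a submanifold of codimension four changes neither \(\pi_1\) nor
  \(\pi_2\). So the second claim follows from the homotopy sequence of
  \(Y_0\to\cU\). The constant \(\Phi(U_0,U_1,U_2,U_3)\) is zero because
  \(U_{v_1}\) has zeros. Hence the closed one-forms
  \(\Phi(U_i,U_j,U_k,\cdot)\) vanish on the orbits. Loops in an orbit generate
  \(\pi_1(Y)\), so these forms have invariant primitives.
\end{proof}

\begin{proposition}
  \label{prop:hol}
  Let \(W\subset\bR^4\) be the span of \(v_1,\dots,v_m\), and let
  \(k=\dim W\). For \(v\in W^\perp\) the vector field \(U_v\) is parallel. The
  restricted holonomy group of \(g\) is \(\SU(2)\), \(\SU(3)\), \(G_2\) or
  \(\Spin(7)\) according as \(k=1,2,3\) or \(4\).
\end{proposition}

\begin{proof}
  Let \(v\in W^\perp\). Then \(\widetilde Vv=v\), and \(d\widetilde\theta\)
  takes values in \(W\). So \(\tg(U_v,\cdot)=v^t\widetilde\theta\) is closed.
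  The one-form \(\gamma=(g-\tg)(U_v,\cdot)\) lies in \(L^4\), and
  \(d\gamma=d(g(U_v,\cdot))\). As \(U_v\) is a Killing field of a Ricci-flat
  metric, \(d^*d\gamma=0\) with respect to \(g\). Let \(\chi_r\) be a cut-off
  function equal to \(1\) for \(|x|\le r\) and \(0\) for \(|x|\ge2r\), with
  \(|d\chi_r|\le C/r\). Quartic volume growth gives
  \(\norm{d\chi_r}_{L^4}\le C\). Pairing \(d^*d\gamma\) with
  \(\chi_r^2\gamma\), we get
  \[
    \norm{\chi_rd\gamma}_{L^2}\le2\norm{d\chi_r\wedge\gamma}_{L^2}
    \le C\norm\gamma_{L^4(|x|\ge r)}\longrightarrow0.
  \]
  So \(d\gamma=0\) and \(U_v\) is parallel.

  Next choose points \(p_n\in Y\) with \(\rho(p_n)\to\infty\). If \(\cL\) is
  infinite, points with \(\rho_\ell=\delta_\ell/2\) will do. By
  \eqref{eq:weights} and Proposition~\ref{prop:pert}, the curvature
  \(d\theta\), the coefficients of \(\Phi-\Phi^0\) and their first derivatives
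  tend to zero at \(p_n\). Hence \(|\nabla U_v|(p_n)\to0\) for every
  \(v\in\bR^4\). We now pass to the universal cover. If \(\gamma\) is a
  parallel form there, then its Lie derivative along \(U_v\) is parallel and
  is bounded by \(C|\nabla U_v||\gamma|\), so it vanishes. Thus all parallel
  forms are invariant.

  Let \(X\) be a parallel vector field. It commutes with the \(U_v\) and
  preserves \(\Phi\). So \(g(X,U_v)\) and \(\Phi(X,U_v,U_{v'},U_{v''})\) are
  constant. They vanish when \(v=v_a\), because \(U_{v_a}\) has zeros. They
  therefore define an element of
  \[
    (\bR^4/W)^*\oplus\Lambda^3(\bR^4/W)^*.
  \]
  This element determines \(X\). Indeed, for \(\Phi^0\) these quantities give
  the components \(\theta_j(X)\) and \(dx_j(X)\), and injectivity persists at
  \(p_n\) for large \(n\). So the space of parallel vector fields has
  dimension \(4-k\) if \(k\ge2\), and dimension \(3\) or \(4\) if \(k=1\).

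  The restricted holonomy group of a torsion-free \(\Spin(7)\)-manifold is one
  of
  \[
    1,\quad\SU(2),\quad\SU(3),\quad G_2,\quad\SU(2)\times\SU(2),\quad
    \Symp(2),\quad\SU(4),\quad\Spin(7),
  \]
  acting in the standard way \cite[\S10.5]{Joyce}. The first four fix
  subspaces of dimensions \(8,4,2,1\), and the others fix no non-zero vector.
  This settles the cases \(k\le3\).

  Suppose \(k=4\) and the restricted holonomy is not \(\Spin(7)\). Then it
  lies in a copy of \(\SU(4)\), so there are two independent parallel spinors.
  The spin bundles are \(\bR\oplus\Lambda^2_7\) and \(\Lambda^1\), and there
  are no parallel vector fields. Hence \(\Lambda^2_7\) has a parallel section
  \(\gamma\ne0\). Let \(\gamma\cdot\Phi\) be the parallel four-form obtained
  by letting \(\gamma\) act as a skew endomorphism. The constants
  \(\gamma(U_i,U_j)\) and \((\gamma\cdot\Phi)(U_0,U_1,U_2,U_3)\) all vanish,
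  because the \(v_a\) span \(\bR^4\).

  As before, we reach a contradiction once we show that, for \(\Phi^0\), these
  seven numbers determine \(\gamma\in\Lambda^2_7\). The projection onto
  \(\Lambda^2_7\) is \(\pi_7\sigma=\frac14(\sigma+*_0(\Phi^0\wedge\sigma))\).
  Since \(\Phi^0\wedge\theta_{0123}=0\), we have
  \(\langle\pi_7\sigma,\sigma'\rangle=\frac14\langle\sigma,\sigma'\rangle\)
  for \(\sigma,\sigma'\) in the span of the \(\theta_{ij}\). So restriction to
  the orbit has rank six on \(\Lambda^2_7\), and its kernel is spanned by the
  form \(\omega\) of \eqref{eq:model}. Finally
  \(\omega\cdot\Phi^0=\pm4\re\Omega\), which is non-zero on the orbit.
\end{proof}

Let us recall Madsen's correspondence \cite[\S3]{Madsen}. Suppose \(T^3\) acts
freely on a torsion-free \(\Spin(7)\)-manifold, with multi-moment map \(\nu\),
so that \(d\nu=\Phi(U_1,U_2,U_3,\cdot)\). Then \(d\nu\) has no zeros; put
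\(h=|d\nu|^{-1}\). Each level set \(\cX_t=\nu^{-1}(t)\) is a \(T^3\)-bundle
with connection over a four-manifold \(M\), the reduction. The reduction
carries a volume form and a \emph{weakly coherent symplectic triple}
\(\sigma_1,\sigma_2,\sigma_3\), meaning three closed two-forms that span a
maximal positive subspace at each point. These data are real-analytic, and the
curvature \(F\) satisfies
\begin{equation}
  \label{eq:curv}
  F_i\wedge\sigma_j=F_j\wedge\sigma_i.
\end{equation}
Conversely, such data determine \(h\) and a cosymplectic \(G_2\)-structure
\((\phi,\psi)\) on the bundle. The four-form \(h\,dt\wedge\phi+\psi\) is then
recovered, in a neighbourhood of \(t=0\), as the unique real-analytic solution
of the flow
\begin{equation}
  \label{eq:flow}
  \psi'=d(h\phi).
\end{equation}

\begin{proposition}
  \label{prop:eternal}
  Suppose \(v_a\in\{1\}\times\bZ^3\) for all \(a\), and that \(\eps(\cL)\) is
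  sufficiently small in terms of these vectors. Then the torus \(T^3\)
  generated by \(U_1,U_2,U_3\) acts freely on \(Y\). The flow \eqref{eq:flow}
  starting from \(\cX_0\) exists on all of \(\bR\times\cX_0\) and gives
  \((Y,\Phi)\). Moreover, \(\cX_0\) is equivariantly diffeomorphic to the
  hypersurface \(\{x_0=0\}\).
\end{proposition}

\begin{proof}
  Each circle \(T_a\) meets \(T^3\) trivially, so the action is free. By
  \eqref{eq:ansatz} we have \(\tPhi(U_1,U_2,U_3,\cdot)=dx_0\). The \(U_i\) are
  bounded, so \eqref{eq:close} gives \(|d\nu-dx_0|\le C\eps^2\). We also have
  \(C^{-1}\le|dx_0|_{\tg}\le1\). The lower bound holds on \(\{\rho\ge1\}\)
  because \(\widetilde V\) is bounded there. On \(\{\rho_\ell\le1\}\),
  \(\ell\in\cL_a\), it holds because \(u_a^\flat\) is a unit one-form whose
  inner product with \(dx_0\) is \(1/|v_a|\).

  Hence \(h\) is bounded when \(\eps\) is small. The invariant vector field
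  \(h^2(d\nu)^\sharp\) has length \(h\), so it is complete. It increases
  \(\nu\) at unit rate and thus identifies \(Y\) with \(\bR\times\cX_0\). In
  this description \(\Phi=h\,dt\wedge\phi+\psi\), and \(d\Phi=0\) gives
  \eqref{eq:flow} for all \(t\).

  The \(\tg\)-gradient of \(x_0\), divided by \(|dx_0|^2_{\tg}\), is also
  invariant and complete. Along it the derivative of \(x_0\) is \(1\), and the
  derivative of \(\nu\) lies in \([\frac12,2]\). So each integral curve meets
  each of \(\{x_0=0\}\) and \(\cX_0\) exactly once, and transversally.
\end{proof}

The reductions obtained in this way are not compact. A standard splitting
argument shows that this cannot be avoided.

\begin{proposition}
  \label{prop:rigid}
  Consider a connected complete torsion-free \(\Spin(7)\)-manifold with a free
  \(T^3\) symmetry and a multi-moment map. If some reduction has a compact
  component, then the restricted holonomy is contained in \(\SU(2)\).
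\end{proposition}

\begin{proof}
  Let \(L\) be a compact component of a level set of \(\nu\). It is a
  two-sided hypersurface. After passing to an infinite cyclic cover if
  necessary, we may assume that it separates. Neither side has compact
  closure, since otherwise \(\nu\) would have a critical point. So there are
  at least two ends. By the Cheeger-Gromoll theorem \cite{CG}, a complete
  Ricci-flat manifold with at least two ends is a product \(\bR\times L'\)
  with \(L'\) compact. Isometries preserve this splitting, and Killing fields
  on \(L'\) are parallel by Bochner's formula. So \(U_1,U_2,U_3\) are
  parallel. The subgroup of \(\Spin(7)\) fixing three independent vectors is
  \(\SU(2)\).
\end{proof}

For \(1\le N\le\infty\), let \(M_N\) be the smooth four-manifold underlying the
multi-Taub-NUT space with \(N\) centres \cite{GH,AKL}. Thus we take \(N\)
points \(p_1,p_2,\dots\), in order along a line in \(\bR^3\) and without
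accumulation point. We form the circle bundle of degree one about each
\(p_j\), and add a fixed point over each \(p_j\) using the Hopf map. The
spheres \(\Sigma_j\) over the segments \([p_j,p_{j+1}]\), oriented by the
segment and the circle action, form a basis of \(H_2(M_N,\bZ)\). As \(M_N\) is
simply connected, a principal \(T^3\)-bundle is determined by its Chern class
\(c\colon H_2(M_N,\bZ)\to\bZ^3\).

Putting the pieces together, we arrive at the main result.

\begin{theorem}
  \label{thm:main}
  Let \(\cX\) be any principal \(T^3\)-bundle over \(M_N\), with Chern class
  \(c\). If \(N=\infty\), assume that the sequence
  \(c(\Sigma_1+\dots+\Sigma_j)\) is bounded. Then there are a weakly coherent
  symplectic triple and a volume form on \(M_N\), and a connection on \(\cX\)
  satisfying \eqref{eq:curv}, with the following properties.
  \begin{enumerate}
  \item[\upshape(i)] The flow \eqref{eq:flow} exists for all \(t\in\bR\) and
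    defines a complete torsion-free \(\Spin(7)\)-structure on \(\bR\times\cX\)
    with free \(T^3\) symmetry.
  \item[\upshape(ii)] The restricted holonomy group is \(\SU(2)\), \(\SU(3)\),
    \(G_2\) or \(\Spin(7)\) according as \(c\) has rank \(0\), \(1\), \(2\) or
    \(3\).
  \item[\upshape(iii)] The structure is toric, its curvature is bounded, and
    balls of radius \(r\ge1\) have volume comparable to \(r^4\).
  \end{enumerate}

  In contrast, no data on a compact four-manifold give a complete metric with
  free multi-Hamiltonian \(T^3\) symmetry whose restricted holonomy is larger
  than \(\SU(2)\).
\end{theorem}

\begin{proof}
  Put \(n_1=0\) and \(n_{j+1}=n_j+c(\Sigma_j)\). The vectors \((1,n_j)\) take
  finitely many values \(v_1,\dots,v_m\). These are primitive and pairwise
  independent, and their span has dimension one more than the rank of \(c\).
  Choose \(z\in\bR^3\setminus\{0\}\) that is not a multiple of any
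  \(n_i-n_j\). For \(\lambda>0\) consider the lines
  \[
    \ell_j=(0,p_j)+\bR\,(1,n_j),\qquad p_j=2^j\lambda z.
  \]
  The vector \((0,z)\) lies in none of the finitely many spaces spanned by a
  pair \(v_a,v_b\). So the distance between \(\ell_i\) and \(\ell_j\) is at
  least \(c_0\lambda|2^i-2^j|\), with \(c_0>0\) independent of \(i\), \(j\)
  and \(\lambda\). Hence \(\delta_{\ell_j}\ge c_0\lambda2^{j-1}\), and
  \(\eps\to0\) as \(\lambda\to\infty\). For large \(\lambda\), the results of
  section~\ref{sec:pert} and Propositions \ref{prop:top}--\ref{prop:eternal}
  give (i)--(iii) for the \(T^3\)-bundle \(\{x_0=0\}\).

  It remains to identify this bundle. Its base has an action of the circle
  \(T^4/T^3\), onto which each \(T_a\) maps isomorphically, and the orbit
  space is \(\bR^3\). The action is free except over the points \(p_j\). By
  \eqref{eq:tube}, the projection near \(p_j\) is the Hopf map followed by the
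  linear projection \(u_a^\perp\to\{x_0=0\}\) along \(u_a\). This linear map
  preserves orientation, since \(u_a\) has positive \(x_0\)-component. So the
  base is \(M_N\).

  Lift the segment \([p_j,p_{j+1}]\) to a path in \(\{x_0=0\}\subset Y\).
  Sweep its two halves by the circles generated by \((1,n_j)\) and
  \((1,n_{j+1})\), respectively. This gives sections of the \(T^3\)-bundle
  over the two hemispheres of \(\Sigma_j\). Along the equator they differ by
  the loop \(s\mapsto s(n_{j+1}-n_j)\), \(0\le s\le2\pi\). So the Chern class
  is \(c\), up to an overall sign that can be absorbed by replacing every
  \(n_j\) with \(-n_j\).

  The final assertion is Proposition~\ref{prop:rigid}.
\end{proof}

\begin{remark}
  The theorem provides suitable data on each bundle. It does not characterise
  all data that lead to complete metrics. Note also that only
  Proposition~\ref{prop:eternal} restricts the directions \(v_a\). Thus any
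  non-empty finite family of disjoint lines with rational directions gives,
  after dilation, a complete toric \(\Spin(7)\)-manifold, which has full
  holonomy when the directions span \(\bR^4\).
\end{remark}

\section{Examples}

We finish with simply connected examples for each of the two exceptional
holonomy groups. In both cases we describe the bundle by the vectors
\(n_j\in\bZ^3\) from the proof of Theorem~\ref{thm:main}.

\begin{example}[Holonomy \(\Spin(7)\)]
  Let \(4\le N\le\infty\). Take \(n_2,n_3,n_4\) to be the standard basis of
  \(\bZ^3\), and let all other \(n_j\) be zero. The vectors \((1,n_j)\)
  generate \(\bZ^4\). By Proposition~\ref{prop:top}, the manifold
  \(Y=\bR\times\cX\) is simply connected and \(b_2(Y)=N-4\). So each of
  \(0,1,2,\dots,\infty\) is the second Betti number of a complete simply
  connected toric manifold with holonomy \(\Spin(7)\), quartic volume growth
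  and a free \(T^3\) symmetry.

  The reductions have \(b_2(M_N)=N-1\), which takes every value from \(3\) to
  \(\infty\). No smaller value is possible for a simply connected manifold
  \(\bR\times\cX\), because the Chern class of a simply connected
  \(T^3\)-bundle maps onto \(\bZ^3\).
\end{example}

\begin{example}[Holonomy \(G_2\)]
  Let \(3\le N\le\infty\). Take \(n_2=(1,0,0)\) and \(n_3=(0,1,0)\), and let
  all other \(n_j\) be zero. Then \(W=e_3^\perp\), so \(U_3\) is parallel by
  Proposition~\ref{prop:hol}. The proof of that proposition shows that \(U_3\)
  has unit length and is orthogonal to \(U_0,U_1,U_2\). It generates a free
  circle action, and an orbit generates \(\pi_1(Y)=\bZ\).

  The quotient \(Y/S^1\) is therefore a complete simply connected
  seven-manifold with \(b_2=N-3\). The parallel three-form \(U_3\hook\Phi\)
  descends to it and defines a metric with holonomy \(G_2\) and quartic volume
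  growth. The multi-moment maps descend as well, so this \(G_2\)-manifold is
  toric in the sense of \cite{MS-G2}. The two-torus generated by \(U_1,U_2\)
  acts freely on it. For \(N=\infty\) it has infinite topological type.
\end{example}

\begin{thebibliography}{99}
\small

\bibitem{AKL} M.~T. Anderson, P.~B. Kronheimer and C.~LeBrun, \emph{Complete
  Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math.
  Phys. \textbf{125} (1989), 637--642.

\bibitem{Bryant} R.~L. Bryant, \emph{Metrics with exceptional holonomy}, Ann.
  of Math. \textbf{126} (1987), 525--576.

\bibitem{BS} R.~L. Bryant and S.~M. Salamon, \emph{On the construction of some
  complete metrics with exceptional holonomy}, Duke Math. J. \textbf{58}
  (1989), 829--850.

\bibitem{Cavalleri} N.~Cavalleri, \emph{Complete non-compact
  \(\Spin(7)\)-manifolds from \(T^2\)-bundles over AC Calabi Yau manifolds},
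  arXiv:2407.19486.

\bibitem{CG} J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for
  manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6}
  (1971), 119--128.

\bibitem{CF} R.~R. Coifman and C.~Fefferman, \emph{Weighted norm inequalities
  for maximal functions and singular integrals}, Studia Math. \textbf{51}
  (1974), 241--250.

\bibitem{Foscolo} L.~Foscolo, \emph{Complete non-compact \(\Spin(7)\)
  manifolds from self-dual Einstein 4-orbifolds}, Geom. Topol. \textbf{25}
  (2021), 339--408.

\bibitem{FHN} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, \emph{Complete
  noncompact \(G_2\)-manifolds from asymptotically conical Calabi-Yau
  3-folds}, Duke Math. J. \textbf{170} (2021), 3323--3416.

\bibitem{GH} G.~W. Gibbons and S.~W. Hawking, \emph{Gravitational
  multi-instantons}, Phys. Lett. B \textbf{78} (1978), 430--432.

\bibitem{Gubser} S.~S. Gubser, \emph{TASI lectures: special holonomy in string
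  theory and M-theory}, arXiv:hep-th/0201114.

\bibitem{Joyce96} D.~D. Joyce, \emph{Compact 8-manifolds with holonomy
  \(\Spin(7)\)}, Invent. Math. \textbf{123} (1996), 507--552.

\bibitem{Joyce} D.~D. Joyce, \emph{Compact manifolds with special holonomy},
  Oxford University Press, 2000.

\bibitem{Kovalev} A.~Kovalev, \emph{Asymptotically cylindrical manifolds with
  holonomy \(\Spin(7)\). I}, arXiv:1309.5027.

\bibitem{Li} Y.~Li, \emph{SYZ geometry for Calabi-Yau 3-folds: Taub-NUT and
  Ooguri-Vafa type metrics}, Mem. Amer. Math. Soc. \textbf{292} (2023).

\bibitem{Ma} T.~Ma, \emph{New Calabi-Yau metrics of Taub-NUT type on
  \(\mathbb C^{N+1}\)}, arXiv:2601.06756.

\bibitem{Madsen} T.~B. Madsen, \emph{\(\Spin(7)\)-manifolds with three-torus
  symmetry}, arXiv:1104.3089.

\bibitem{MS-G2} T.~B. Madsen and A.~Swann, \emph{Toric geometry of
  \(G_2\)-manifolds}, arXiv:1803.06646.

\bibitem{MS-Spin7} T.~B. Madsen and A.~Swann, \emph{Toric geometry of
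  \(\Spin(7)\)-manifolds}, arXiv:1810.12962.

\bibitem{YZ} C.~Yao and Z.~Zhou, \emph{Closed \(G_2\)-structures with
  \(\mathbb T^3\)-symmetry and hypersymplectic structures}, arXiv:2601.13747.

\end{thebibliography}

\end{document}
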